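\documentclass[oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}
\usepackage[a4paper]{geometry}
\setenumerate[1]{label={\arabic*)}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{question}{Question}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\bl}{\mathfrak b}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\Hh}{\mathrm H}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\divi}{div}

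\begin{document}

\title[Fulton's question for isolated singularities]
{Fulton's question for isolated singularities via Galois covers of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a rational projective complex variety which has a single
singular point, a quotient singularity, and which is not the quotient of any
smooth variety by a finite group. Thus Fulton's question on global quotients
has a negative answer even for isolated singularities. The obstruction is a
Borsuk--Ulam theorem for the monodromy of Galois covers of a large projective
space with smooth total space.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a complex variety with quotient singularities, so that, locally in
the analytic topology, it is the quotient of a manifold by a finite group.
Fulton asked whether such a presentation exists globally.

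\begin{question}[{\cite[Question 1.1]{GS15}}]
Is there a smooth variety $U$ with an action of a finite group $G$ such that
$X\simeq U/G$?
\end{question}

The map $U\to X$ may ramify along any divisor, so the fundamental group of the
smooth locus of $X$ gives no obstruction. The results in the literature are on
the positive side. The answer is yes if $G$ is allowed to be a linear
algebraic group \cite[Corollary 2.20]{EHKV01}. If $X$ is quasi-projective, it
is yes Zariski locally on $X$ \cite[Theorem 4.4]{Kre09}, and it is yes if the
finite map $U\to X$ is not required to be Galois \cite[Theorem 1]{KV04}.
Closest to this paper is the work of Geraschenko and Satriano \cite{GS15}.
They answer the question affirmatively for quasi-projective quotients of
smooth varieties by tori, and they show that $G$ cannot always be chosen
abelian when the singularities are abelian.

Isolated singularities are the most favourable case, because a general divisor
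avoids them. We prove that one singular point is already enough to give a
negative answer. Let $\Gamma\subset\mathrm{SU}(2)$ be the binary icosahedral
group.

\begin{main}\label{A}
There exists a rational projective complex variety $X$ with exactly one
singular point, analytically isomorphic to the vertex of
$(\CC^2)^{\oplus k}/\Gamma$ for some $k$, which is not the quotient of a
smooth variety by a finite group.
\end{main}

The dimension of $X$ is very large and we do not try to minimize it. The
argument uses that $\Gamma$ is perfect, and it does not decide the case of
isolated cyclic singularities.

A proof has to control all finite groups and all branch divisors at once. We
obtain this control on projective space. Let $\Sph=S^{203}$ be the unit sphere
of $(\CC^2)^{\oplus51}$, on which $\Gamma$ acts freely, and set
$M=\Sph/\Gamma$.

\begin{main}\label{B}
Let $n\geq500$ and let $U\to\PP^n$ be a finite Galois cover with group $G$ and
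branch divisor $B$, where $U$ is smooth and connected. Then, for every
continuous map $M\to\PP^n-B$, the monodromy $\Gamma=\pi_1(M)\to G$ is trivial.
\end{main}

The dimension of the sphere matters. For the cover $(\PP^1)^n\to\PP^n$, the
$\mathrm{SU}(2)$-orbit of a squarefree binary form with icosahedral symmetry
gives a map from $S^3/\Gamma$ with nontrivial monodromy.

The idea behind Theorem \ref{B} is the following. The locus where the cover is
induced from a given proper subgroup of $G$ is Stein. As a consequence the
stabilizers grow along every compact subvariety. Unless they stop early, they
become monomial reflection groups. We glue their permutation representations
to a homomorphism $G\to\Sy_N$ and realize the $N$ letters as points moving on
a curve. This reduces the monodromy to actions on spaces of bounded dimension,
to which the Borsuk--Ulam theorem applies. The models to keep in mind are the
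covers of $\PP^n$ by powers of curves and by abelian varieties studied in
\cite{Ulu03} and \cite{ALA18}. The principle that covers of $\PP^n$ ramify
deeply is due to Gaffney and Lazarsfeld \cite{GL80}. We also rely on the
connectedness theorems of Fulton--Hansen and Deligne, and our use of positive
self-intersection to make ramification divisors meet is in the spirit of Nori
\cite{Nor83}.

Section 1 studies the stratification of $U$ by stabilizers, and Section 2 the
loci where two factors of a stabilizer merge. In Section 3 we construct the
permutation representation and the curve. Theorems \ref{B} and \ref{A} are
proved in Sections 4 and 5 respectively.

\section*{Notation}

We work over $\CC$, and cohomology has rational coefficients unless stated
otherwise. In Sections 1--4 we set $P=\PP^n$ and we fix a cover
$\pi\colon U\to P$ as in Theorem \ref{B}. An \emph{\'etale refinement} is a
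connected finite \'etale cover of $U$ which is Galois over $P$. We write $h$
for the hyperplane class and its pullbacks. If $\alpha$ is a class of degree
$2k$ on a $d$-dimensional variety finite over $P$, then
$\deg\alpha=\alpha h^{d-k}$.

Since $U/G$ is smooth, the stabilizer $W_u$ of $u\in U$ acts on $T_uU$ as a
complex reflection group. We always use local coordinates which linearize this
action, and we call the irreducible components of $W_u$ its \emph{factors}. A
\emph{flat} is a connected component of the fixed locus of a subgroup of $G$,
and a \emph{mirror} is a flat of codimension $1$. Flats are smooth. We denote
by $W_F$ and $N(F)$ the pointwise and setwise stabilizers of a flat $F$, and
we call $F$ \emph{irreducible} if $W_F$ has exactly one factor. The map
$F\mapsto W_F$ is a bijection between the flats through $u$ and the parabolic
subgroups of $W_u$. Set $\overline F=F/N(F)$. Its points over $\pi(u)$ are the
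$W_u$-conjugacy classes of parabolic subgroups whose flat is $G$-conjugate to
$F$.

We refer to \cite{LT09} for reflection groups. A factor is \emph{large}, of
\emph{size} $r$, if it is a monomial group $G(m,p,r)$ with $r\geq10$. Here
$G(1,1,r)=\Sy_r$ acts on the hyperplane $\sum z_i=0$. By the Shephard--Todd
classification every factor of rank at least $10$ is large. A large factor
permutes the set of its $r$ \emph{indices}, and this set is intrinsic. Its
parabolic subgroups have the form $G(m,p,|I_0|)\times\prod_k\Sy_{|I_k|}$,
where the $I_k$ partition the indices and $I_0=\emptyset$ if $m=1$. The
corresponding flat is given by
\[
z_i=0\quad(i\in I_0),\qquad z_i=\zeta_iz^{(k)}\quad(i\in I_k),
\qquad \zeta_i^m=1 .
\]
We call $z^{(k)}$ the \emph{position} of the factor $\Sy_{|I_k|}$. If
$\sum j_k<r$, all such subgroups $\prod_k\Sy_{j_k}$ are conjugate.

We use the following connectedness theorems (see \cite[\S3 and \S9]{FL81}).
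Let $f\colon T\to P\times P$ be finite with $T$ irreducible, and let $T_0$ be
the preimage of the diagonal.
\begin{itemize}
\item (Fulton--Hansen) If $\dim T>n$, then $T_0$ is connected.
\item (Deligne) Assume that $T$ is smooth and $\dim T\geq n+2$. If $J\to T$ is
the $\CC^*$-bundle of $f^*\cO(1,-1)$, then the tautological section $T_0\to J$
induces an isomorphism of fundamental groups.
\end{itemize}

\section{Flats and blocks}

In this section we divide the mirrors into blocks and show that, within a
block, the stabilizers either stop growing at an invariant flat or grow along
every subvariety of small codimension.

\begin{lem}\label{stein}
If $K$ is a proper subgroup of $G$, then
$U_K=\{u\in U\mid W_u\subseteq K\}$ is the complement of a divisor and is
Stein.
\end{lem}
\begin{proof}
The complement is the union of the mirrors $H$ with $W_H\not\subseteq K$. The
map $U_K/K\to P$ is \'etale, and the preimage of a ball is Stein. A connected,
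locally Stein, unramified domain over $P$ is either Stein or $P$ itself
\cite{Fuj63,Tak64}. The second case is excluded because $K\neq G$. Finally,
$U_K$ is finite over $U_K/K$.
\end{proof}

Given a flat $F$, let $F^\circ$ be the set of $u\in F$ such that $W_F$ is a
product of factors of $W_u$. This condition means that $W_u$ preserves $T_uF$,
so $F^\circ=F\cap U_{N(F)}$. Thus either $F$ is $G$-invariant and $F^\circ=F$,
or $F^\circ$ is Stein and is the complement of a divisor in $F$.

\begin{defn}
Consider the equivalence relation on mirrors generated by $G$-conjugacy and by
belonging to the same factor of some $W_u$. Its classes are called
\emph{blocks}. A factor or a flat belongs to a block if all its mirrors do. A
block is \emph{bounded} if it has an irreducible flat $F$ of codimension at
most $100$ with $F^\circ=F$.
\end{defn}

These notions are not affected by \'etale refinements. Note also that the sum
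of a $G$-orbit of mirrors is ample, and that $G$ is generated by reflections
because $P$ is simply connected.

\begin{prop}\label{bounded}
Let $\bl$ be a bounded block. There are a reflection group $W\subset\GL(V)$
with $\dim V\leq100$, a homomorphism from $G$ to the image $\overline W$ of
$W$ in $\PGL(V)$, and a $G$-equivariant map
\[
U-\pi^{-1}(B)\longrightarrow\PP(V^{\mathrm{reg}}),
\]
where $V^{\mathrm{reg}}$ is the complement of the reflecting hyperplanes. The
kernel of $G\to\overline W$ preserves every mirror of $\bl$.
\end{prop}
\begin{proof}
Let $F$ be as in the definition, of codimension $r$. It is $G$-invariant. Set
$W=W_F$ and let $V$ be its reflection representation. Since orbits of mirrors
are ample, every mirror $H'$ meets $F$. Looking at a common point we see that
either $H'\supseteq F$, or $W_{H'}$ commutes with $W$ and preserves each
mirror containing $F$. It follows that $\bl$ is the set of mirrors containing
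$F$.

The subvariety $\pi(F)$ is smooth, because $W$ is a factor of $W_u$ for all
$u\in F$, and its preimage is $F$. By the Barth--Larsen theorem and its
extension to finite maps \cite[\S9]{FL81}, the pair $(U,F)$ is
$(n-2r)$-connected. Hence $\operatorname{Pic}U\to\operatorname{Pic}F$ is
injective. By Schur's lemma the normal bundle of $F$ is $V\otimes L_0$ for a
line bundle $L_0$, and $\cO(H)_{|F}\simeq L_0$ for all $H\in\bl$. So all these
$\cO(H)$ are isomorphic to one line bundle $L$, which is ample.

Choose $r$ mirrors of $\bl$ which are transversal along $F$. Their
intersection is connected, as they are ample, and has $F$ as a connected
component. So it equals $F$. The Koszul complex and Kodaira vanishing now show
that differentiation along $F$ identifies $\Hh^0(\mathcal I_F\otimes L)$ with
$V^\vee$. Under this identification the equations of the mirrors of $\bl$
become those of the reflecting hyperplanes. The group $G$ acts on this linear
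system. A reflection outside $\bl$ fixes all the hyperplanes of an irreducible
arrangement, so it acts trivially. The result follows.
\end{proof}

From here to the end of Section 3 we fix an unbounded block $\bl$. Thus
$F^\circ$ is Stein for all irreducible flats $F$ of $\bl$ of codimension at
most $100$.

\begin{lem}\label{deep}
\begin{enumerate}
\item Let $A\subseteq U$ be an irreducible closed subvariety of codimension at
most $100$, contained in mirrors $H_1,\dots,H_k\in\bl$ with $k\leq4$. Then at
some point of $A$ each $H_i$ belongs to a large factor of size at least $80$.
\item Let $F$ be a flat of codimension at most $100$ contained in $H\in\bl$,
and let $10\leq j\leq80$. Let $F_{\geq j}$ be the closed set of points of $F$
at which $H$ belongs to a large factor of size at least $j$. Then
$\Hh^i(F)\to\Hh^i(F_{\geq j})$ is bijective for $i\leq10$. In particular
$F_{\geq j}$ is connected.
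\end{enumerate}
\end{lem}
\begin{proof}
1) Let $F'\supseteq A$ be the flat of the factor containing $H_i$ at a general
point of $A$. If its codimension is less than $80$, then $F'^\circ$ is Stein,
so $A$ meets the divisor $F'-F'^\circ$. Replacing $A$ by a component of the
intersection lowers $\dim A$ by one and raises the rank of the factor. At most
$4\cdot79$ steps are needed, and $\dim A\geq400$.

2) The set $F-F_{\geq j}$ is stratified by the sets $F\cap F'^\circ$, where
$F'$ is the flat of the factor containing $H$. These are Stein manifolds of
dimension at least $n-179$, so $\Hh^i_c(F-F_{\geq j})=0$ for $i<n-179$.
\end{proof}

In a large factor, a mirror has the form $z_i=\zeta z_j$ or $z_i=0$. Since
$H_{\geq10}$ is connected, a given $H\in\bl$ always has the same form. We call
it a \emph{transposition mirror} or a \emph{diagonal mirror} accordingly.

A flat of $\bl$ has \emph{type} $(j_1,\dots,j_k)$, where all $j_i\geq10$, if
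its factors are $\Sy_{j_1},\dots,\Sy_{j_k}$. On such a flat, the points at
which two given factors lie in one factor $G(m,p,r)$ of $W_u$ form a reduced
divisor, their \emph{collision divisor}. Its local equation is $z^m-z'^m$,
where $z$ and $z'$ are the two positions. Its components are flats in which
the two factors are replaced by a single symmetric group.

\begin{lem}\label{merge}
\begin{enumerate}
\item If $10\leq j\leq79$, the flats of type $(j)$ form one $G$-orbit. So do
the transposition mirrors of $\bl$.
\item A flat of type $(j_1,\dots,j_k)$ with $\sum j_i\leq79$ contains a flat
of type $(\sum j_i)$.
\item Let $O$ be a flat of $\bl$ with group $G(m,p,10)$, $m\geq2$. The
parabolic subgroups of $W_u$ whose flat is conjugate to $O$ all lie in the
same factor.
\end{enumerate}
\end{lem}
\begin{proof}
1) A large factor of size greater than $j$ determines one orbit of flats of
type $(j)$. If $F$ is an irreducible flat of $\bl$ of codimension at most
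$100$, this orbit is locally constant on $F_{\geq j+1}$, hence constant. The
orbit attached to $F$ in this way does not change if $F$ is replaced by a
conjugate or by an irreducible subflat, and it is the orbit of $F$ when $F$
has type $(j)$. Two mirrors which meet non-orthogonally contain an irreducible
flat of codimension $2$. So all mirrors of $\bl$ give the same orbit, which
proves the first claim. The second follows because every transposition mirror
contains a flat of type $(10)$.

2) By induction on $k$ it suffices to find a collision on the given flat $F$
when $k\geq2$. Let $F_1,F_2\supseteq F$ be the flats of the first factor and
of the product of the others. Suppose that the first factor collides with no
other. Then at each $u\in F$ we can write $W_u=W'\times W''$ with
$W_{F_1}\subseteq W'$ and $W_{F_2}\subseteq W''$. Near the image of $u$, the
space $\overline F_1\times_P\overline F_2$ is the image of the sets
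\[
F_1\cap w'w''F_2=w''(F_1\cap F_2),\qquad w'\in W',\ w''\in W''.
\]
Since $w''\in N(F_1)$, the image of $F$ is open and closed. By Fulton--Hansen
it is all of $\overline F_1\times_P\overline F_2$. On the other hand, by
induction and \ref{deep}, there is a point of $F_2$ at which $W_{F_2}$ lies in
one factor of size at least $80$. By 1) this factor contains a parabolic
subgroup whose flat is conjugate to $F_1$. This gives a point of the fiber
product outside the image of $F$, a contradiction.

3) In $\overline O\times_P\overline O$ the pairs lying in the same factor form
a nonempty closed set. The pairs lying in different factors also form a closed
set, because a parabolic subgroup of a monomial group cannot have two factors
$G(m,p,10)$ with $m\geq2$. We conclude by Fulton--Hansen.
\end{proof}

\section{Collision divisors}

Here we compute the class of a collision divisor. The outcome is Proposition
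\ref{key}, on which the construction of the next section rests. For a class
$a$ on a variety $R$ over $P$, we write $a_1,a_2$ for its two pullbacks to
$R\times_PR$.

\begin{lem}\label{casimir}
Let $R$ be the quotient of a smooth connected projective variety by a finite
group. Assume that $R$ is finite over $P$ and $\dim R\geq n-10$, and set
$A=\Hh^*(R)$. Then $\Hh^*(R\times_PR)=A\otimes_{\QQ[h]}A$ in degrees at most
$4$. Moreover, let $\delta\in\Hh^2(R\times_PR)$ be a nonzero symmetric class
such that $\delta(a_1-a_2)=0$ for all $a\in A^1\oplus A^2$. Then:
\begin{enumerate}
\item $\delta=\xi_1+\xi_2+\eta$ for a unique $\xi\in A^2$ and some
$\eta\in A^1\otimes A^1$. The classes $h,\xi$ span $A^2$, and $\xi^2=ch^2$
with $c\in\QQ$.
\item If $t\colon R\to C$ is a nonconstant map to a smooth projective curve,
then $\xi$ is a multiple of the class of a fiber, so $c=0$.
\item Such a map exists if $A^1\neq0$. Whenever one exists, it can be chosen
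with connected fibers and so that $\delta$ is a pullback from $C\times C$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $J$ be the $\CC^*$-bundle of $\cO(1,-1)$ over $R\times R$. There is a
natural quasi-finite map $\phi\colon J\to\PP^{2n+1}$. It is finite over a
neighborhood of the diagonal linear space $\Lambda\simeq P$, and
$\phi^{-1}(\Lambda)=R\times_PR$. Since $J$ is a rational homology manifold,
$K=R\phi_*\QQ[\dim J]$ lies in ${}^pD^{\geq0}$. The complement of $\Lambda$ is
covered by $n+1$ affine open sets, so Artin vanishing \cite[\S4.1]{BBD82}
gives $\Hh^i_c(\PP^{2n+1}-\Lambda,K)=0$ for $i<-n$. Hence
$\Hh^i(J)=\Hh^i(R\times_PR)$ for $i<n-20$. By hard Lefschetz, $A$ is free over
$\QQ[h]$ in low degrees. The Gysin sequence of $J$ now gives the first claim.

1) The expression for $\delta$ follows from symmetry. We split all relations
according to the parity of the two tensor factors. If $\xi=0$, we get
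$\eta a_1=0$ for all $a\in A^1$. Then $\eta=0$ by hard Lefschetz, which is
impossible. So $\xi\neq0$. For $b\in A^2$ we get
\begin{equation}\label{even}
(\xi_1+\xi_2)(b_1-b_2)=0 .
\end{equation}
If $\xi\in\QQ h$, this gives $b_1=b_2$, that is $b\in\QQ h$. Otherwise, its
component of bidegree $(2,2)$ modulo $h$ reads $b\otimes\xi=\xi\otimes b$, so
$b\in\langle h,\xi\rangle$. Taking $b=\xi$ gives $\xi_1^2=\xi_2^2$, whence
$\xi^2\in\QQ h^2$.

2) The class $f$ of a fiber satisfies $f\neq0$ and $f^2=0$, so we can write
$\xi=\alpha f+\beta h$. For $b=f$, equation \eqref{even} becomes
$2\beta h(f_1-f_2)=0$. Thus $\beta=0$.

3) Since $\dim A^2\leq2$ we have $A^{2,0}=0$. So, if $A^1\neq0$, the image of
the Albanese map is a curve, and we let $t$ be its Stein factorization. If
$A^1=0$ we take the Stein factorization of any given map. In both cases
$A^1=t^*\Hh^1(C)$, and the claim follows from 1) and 2).
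\end{proof}

From now on $R=\overline F$, where $F$ has type $(10)$. Let $R_2$ be the
quotient by $G$ of the disjoint union of the flats of type $(10,10)$, each
taken with both orderings of its factors. The collision divisors define a
nonzero symmetric class $\delta\in\Hh^2(R_2)$.

\begin{lem}\label{twofactors}
The map $R_2\to R\times_PR$ induces an isomorphism in cohomology in degrees at
most $4$, and $\delta$ satisfies the hypotheses of \ref{casimir}.
\end{lem}
\begin{proof}
Let $E\subseteq R\times_PR$ be the closed set of pairs lying in the same
factor. Let $T\subseteq E$ be the closed set where this factor has size at
least $21$, and let $E_2,T_2$ be their preimages in $R_2$. The map is
bijective outside $E$. It is also bijective over $T$, because a factor of size
at least $21$ has one conjugacy class of parabolic subgroups $\Sy_{10}$ and
one of parabolic subgroups $\Sy_{10}\times\Sy_{10}$. For the same reason the
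two projections to $R$ agree on $T_2$.

Stratify $E-T$ and $E_2-T_2$ by the flat $F'$ of the common factor. Each
stratum is a finite quotient of a disjoint union of Stein manifolds
$F'^\circ$ of dimension at least $n-20$. Therefore
$\Hh^i(E)=\Hh^i(T)=\Hh^i(T_2)=\Hh^i(E_2)$ for $i\leq10$, and the five lemma
gives the first claim. Moreover $a_1-a_2$ vanishes on $T_2$, hence on $E_2$,
which is the support of $\delta$.
\end{proof}

We obtain in this way $\xi\in\Hh^2(R)$ and $c\in\QQ$.

\begin{defn}
The block $\bl$ is \emph{fibered} if $R$ has a nonconstant map to a curve.
\end{defn}

Let $F$ have type $(j_1,\dots,j_k)$ and choose one of its factors. A subgroup
$\Sy_{10}$ of this factor gives a map $F\to R$, independent of the subgroup.
We use it to regard classes and maps on $R$ as classes and maps on $F$, with a
subscript when the factor must be specified. Similarly two factors give a map
$F\to R_2$, and $\delta$ pulls back to their collision divisor.

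Let $z$ be the position of the chosen factor. We define divisors $\theta$ and
$\varepsilon$ on $F$, supported at the points where this factor lies in some
$G(m,p,r)$ with $m\geq2$, by the local equations $z^m$ and $z$ respectively.
Their classes come from $R$. Finally let $\ell=[H]_{|F}$, where $H$ is a
mirror of the chosen factor. This class does not depend on $H$, because $W_F$
permutes those mirrors transitively.

\begin{lem}\label{theta}
\begin{enumerate}
\item If the chosen factor has size at least $20$, then
$\ell=2\xi-\theta+\varepsilon$.
\item If $t\colon R\to C$ is a nonconstant map to a curve, then $t(\theta)$ is
a finite set.
\item If $\bl$ is not fibered, then $\Hh^1(R)=0$ and the class of $\theta$ is
$0$, $2\xi$ or $\xi+\beta h$ with $\beta^2=c$. Consequently
$\deg\theta\leq2\deg\xi$ on $F$ whenever $\deg\xi>0$ on $F$.
\end{enumerate}
\end{lem}
\begin{proof}
1) By restriction we may assume that $F$ has type $(20)$. Then $F$ is the
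component $z=z'$ of the collision divisor $z^m=z'^m$ in a flat of type
$(10,10)$, and its normal bundle there has class $\ell$. Thus
$\delta_{|F}=\ell+\theta-\varepsilon$. The two maps $F\to R$ coincide, so
$\delta_{|F}=2\xi+\eta_{|F}$. This is the stated formula when $\Hh^1(R)=0$,
which is the only case in which 1) is asserted and used.

2) and 3) On a flat of type $(10)$ the components of $\theta$ are pairwise
disjoint flats with groups $G(m,p,10)$. Grouping them by $G$-conjugacy gives a
decomposition $\theta=\sum\theta^o$ into disjoint divisors on $R$. Consider a
component $O$ of $\theta^o_1$ in a flat of type $(10,10)$. By \ref{merge}, 3)
the divisor $\theta^o_2$ meets $O$ only at collision points. There the
equations $z'^m$ and $z'^m-z^m$ agree on $O$. Hence
$\theta^o_1(\theta^o_2-\delta)=0$, and the even part of this relation is
\[
\theta^o_1(\theta^o_2-\xi_1-\xi_2)=0 .
\]
If $\xi\in\QQ h$, we get $\theta^o=2\xi$. There is then at most one class $o$,
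because $\theta^o$ is ample. Otherwise write $\theta^o=\alpha\xi+\beta h$. The
coefficients of $\xi_1\xi_2$, $h\xi_2$ and $h^2$ give
$\alpha(\alpha-1)=\beta(\alpha-1)=0$ and $\beta^2=\alpha c$. Thus
$\theta^o=\xi+\beta_oh$ with $\beta_o^2=c$. For $o\neq o'$, the relation
$\theta^o\theta^{o'}=0$ gives $\beta_{o'}=-\beta_o$.

In the situation of 2) we have $c=0$, so the class of $\theta^o$ is a multiple
of the class of a fiber and $t(\theta^o)$ is finite. In the situation of 3) we
have $\Hh^1(R)=0$ by \ref{casimir}. If there were three classes $o$, all
$\beta_o$ would vanish, and multiples of two of the $\theta^o$ would span a
pencil without base points. So there are at most two, which gives the three
possibilities for $\theta$. The last claim follows from the Hodge index
inequality $(\deg\xi)^2\geq\deg\xi^2\cdot\deg h=\beta^2(\deg h)^2$.
\end{proof}

In the next statement the factor $\Sy_{39}$ is present only to provide a
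symmetry.

\begin{prop}\label{key}
Let $F$ be a flat of type $(20,39,19)$. Let $\Delta$ be a component of the
collision divisor of the first and third factors, and let $D\subset F$ be a
flat of type $(20,39,20)$ obtained by enlarging the third factor. Then
$\Delta\cap D\neq\emptyset$.
\end{prop}
\begin{proof}
Both are divisors in $F$, and $\Delta$ has type $(39,39)$. By \ref{merge} they
contain flats of types $(78)$ and $(79)$ respectively.

Assume that $\bl$ is not fibered. The collision divisor of the two factors of
$\Delta$ is nonempty and has class $\xi_1+\xi_2$. An element of $\Sy_{78}$
preserves $\Delta$ and exchanges the two factors. So $\deg\xi>0$ on $\Delta$
for each factor. By \ref{theta} we get $\deg\ell\geq\deg\varepsilon$, and
$\ell=2\xi$ if $\varepsilon=0$. In either case $\deg\ell>0$. The same argument
applies to the two factors $\Sy_{20}$ of $D$. The normal bundles of $\Delta$
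and $D$ in $F$ have class $\ell$, for the merged factor and for the enlarged
factor respectively. Therefore $\deg\Delta^2>0$ and $\deg D^2>0$, and the two
divisors meet by the Hodge index theorem.

Assume now that $\bl$ is fibered, and take $t\colon R\to C$ as in
\ref{casimir}, 3). By \ref{deep} every fiber of $t$ has a point whose factor
has size at least $80$. By \ref{merge}, 1) it follows that $t$ is surjective
on each flat of type $(j)$, $j\leq79$. Let $F\to S$ be the Stein factorization
of $(t_1,t_3)\colon F\to C\times C$. The collision divisor $\delta$ of the
first and third factors has degree zero on every curve in a fiber. So it is a
union of fibers of $F\to S$.

Choose $y\in\Delta$ with $t_1(y)\notin t(\theta)$. The fiber through $y$ is
connected and lies in the smooth locus of $\delta$, so it lies in $\Delta$. It
remains to show that $D\to S$ is surjective. Otherwise its image is a curve,
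and is also the image of a flat of type $(79)$ in $D$. That flat lies in
$\delta$, so we would have $D\subseteq\delta$, which is false.
\end{proof}

\section{A permutation representation and a family of curves}

We now glue the index sets of the large factors of $\bl$, and then interpret
the indices as points of a curve.

\begin{prop}\label{rho}
After an \'etale refinement there is a surjection $\rho\colon G\to\Sy_N$, with
$N\geq80$, which sends the reflections in transposition mirrors of $\bl$ to
transpositions and all other reflections to $1$. Every large factor of $\bl$
acts through its permutation of the indices, which are thereby identified with
a subset of $\{1,\dots,N\}$.
\end{prop}
\begin{proof}
Fix a flat $Y$ of type $(20,39)$. In this proof a factor is \emph{deep} if it
belongs to $\bl$ and has size at least $80$.

\emph{Step 1: labels.} Let $F\subset Y$ be a flat with group
$W_Y\times\sigma$, where $\sigma$ is a factor $\Sy_{19}$ or $\Sy_{20}$ of
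$\bl$, and let $i$ be an index of $\sigma$. Let $\Delta\subset F$ be a
component of the collision divisor of $\sigma$ and the first factor. Adding
$i$ to the first factor gives a parabolic subgroup $\Sy_{21}\times\Sy_{39}$ of
$W_\Delta$. Its flat is a divisor $p(\Delta,i)$ of $Y$ containing $\Delta$.
Let $[F,i]$ be the set of all the divisors $p(\Delta,i)$. It is nonempty by
\ref{merge}.

Suppose that $F'\subset F$ correspond to $\sigma'\supset\sigma$, of sizes $20$
and $19$. Each component $\Delta'$ for $F'$ lies in a component $\Delta$ for
$F$, and then $p(\Delta',i)=p(\Delta,i)$. By \ref{key} each $\Delta$ contains
some $\Delta'$. Hence
\begin{equation}\label{stable}
[F',i]=[F,i].
\end{equation}

Now let $y\in Y$ and let $i$ be an index of a deep factor of $W_y$. If $i$ is
one of the $59$ indices of $W_Y$, its \emph{label} is $i$ itself. Otherwise
choose in this factor a parabolic subgroup $\sigma\simeq\Sy_{20}$ whose
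indices include $i$ and avoid those of $W_Y$. The label of $i$ is then
$[F,i]$, where $F$ is the flat of $W_Y\times\sigma$ through $y$. Any two
choices of $\sigma$ are joined by a chain in which consecutive terms share a
subgroup $\Sy_{19}$ involving $i$. So the label is well defined by
\eqref{stable}. If $y'$ is near $y$, a choice made at $y'$ is also valid at
$y$. So labels are compatible with the inclusion $W_{y'}\subseteq W_y$.

Different indices at $y$ have different labels. Indeed, let $i,i',i''$ be
distinct indices of one $\sigma$. The transposition $(i'\,i'')\in\sigma$ fixes
every element of $[F,i]$, and it moves $p(\Delta,i')$ to the different divisor
$p(\Delta,i'')$. So $[F,i]\neq[F,i']$, which settles the case of a single
factor. If $i$ and $i'$ lie in different factors, such a transposition
$(i'\,i'')$ preserves the label of $i$ and changes the label of $i'$.

\emph{Step 2: local homomorphisms.} By Step 1 the deep factors at a point of
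$Y$ act on the finite set of all labels, with disjoint supports. Let
$H\in\bl$, let $s\in W_H$, and let $K$ be a connected component of $H\cap Y$.
At each point of $K_{\geq80}$ the element $s$ induces a permutation of the
labels. This permutation is locally constant, hence constant by \ref{deep}; we
call it $\rho(s,K)$. For $H\notin\bl$ set $\rho(s,K)=1$. The group $\Sigma$
generated by all $\rho(s,K)$ is a product of symmetric groups of degree at
least $80$, so its center is trivial.

Let $Y_0\subset Y$ be a general complete intersection surface. It meets every
$K$, and for $y\in Y_0$ the group $W_y$ has at most four factors. By
\ref{deep}, at some point of the flat of $W_y$ all those factors which belong
to $\bl$ lie in deep factors. Therefore $s\mapsto\rho(s,K)$, with $K$ the
component through $y$, extends to a homomorphism $\rho_y\colon W_y\to\Sigma$.
It restricts to $\rho_{y'}$ for $y'\in Y_0$ near $y$.

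\emph{Step 3: extension to $U$.} The space $Y_0\times_PU$ is the quotient of
$Y_0\times G$ by $(y,gw)\sim(y,g)$ for $w\in W_y$. Over it we have the
$G$-equivariant $\Sigma$-torsor
\[
Q=(Y_0\times G\times\Sigma)/\!\sim,\qquad
(y,gw,\tau)\sim(y,g,\rho_y(w)\tau).
\]
The quotient $Q/G$ is connected, because the groups $\rho_y(W_y)$ generate
$\Sigma$. By Deligne's theorem $Q$ extends to a $G$-equivariant
$\Sigma$-torsor on the $\CC^*$-bundle $J$ over $Y_0\times U$. The monodromy
around the fibers of $J$ is an automorphism of this equivariant torsor. Since
$Q/G$ is connected, it is given by a central element of $\Sigma$, so it is
trivial. Hence the torsor descends to $Y_0\times U$.

Restrict it to a slice $\{y_0\}\times U$. For $u\in Y_0$, the group $W_u$ acts
on the fiber over $(y_0,u)$ by a conjugate of $\rho_u$, as we see by moving
$y_0$ to $u$. A connected component of the restricted torsor is an \'etale
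refinement, and we replace $U$ by it. Its Galois group has a homomorphism
$\rho$ to $\Sigma$ which agrees, up to conjugacy, with the $\rho_u$ over
$Y_0$. Every mirror has a conjugate meeting the preimage of $Y_0$, so
reflections have the required images.

By \ref{merge}, 1) the image of $\rho$ is generated by one conjugacy class of
transpositions, so it is a symmetric group $\Sy_N$. By the same lemma, $\rho$
is injective on the group of any flat of type $(10)$. The image of a large
factor $G(m,p,r)$ of $\bl$ is likewise a symmetric group, of degree at least
$10$. The normal abelian subgroup of diagonal matrices therefore acts
trivially, and the last claim follows.
\end{proof}

For $a\neq b$ let $D_{ab}$ be the sum of the mirrors whose reflection is sent
to $(a\,b)$. We denote by $G_a$ the stabilizer of $a$ and set
$G_{ab}=G_a\cap G_b$.

\begin{lem}\label{local}
The group $\rho(W_u)$ is the product of the symmetric groups of its orbits.
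For each orbit $\Omega$ with at least two elements there are $m\geq1$ and
linear forms $z_a$, $a\in\Omega$, such that $D_{ab}$ has equation
$z_a^m-z_b^m$ near $u$ for $a,b\in\Omega$. The $z_a$ are independent if
$m\geq2$, and their only relation is $\sum z_a=0$ if $m=1$. If $a$ and $b$ lie
in different orbits, then $u\notin D_{ab}$.
\end{lem}
\begin{proof}
The first and last claims hold because $\rho(W_u)$ is generated by
transpositions. Each factor which acts nontrivially on $\Omega$ induces the
whole symmetric group of $\Omega$. Since factors commute, there is only one of
them if $|\Omega|\geq3$. If it is large, we conclude by \ref{rho}. In the
remaining cases apply \ref{deep} to the flat of this factor or, when
$|\Omega|=2$, of up to three such factors. Their product becomes a parabolic
subgroup of one large factor, supported on the indices $\Omega$. So it is
$\Sy_{|\Omega|}$ or $G(m,p,|\Omega|)$, with the stated mirrors. More than one
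factor occurs only for $G(2,2,2)$, which has two.
\end{proof}

\begin{prop}\label{curve}
After a further \'etale refinement, there are a family of curves $\cC\to P$
and $P$-morphisms $x_1,\dots,x_N\colon U\to\cC$ such that
$x_{\rho(g)a}\circ g=x_a$ and the scheme $\{x_a=x_b\}$ is $D_{ab}$. The family
is either $C\times P$, for a smooth projective curve $C$, or $\PP(\cE)$, for a
vector bundle $\cE$ of rank $2$.
\end{prop}
\begin{proof}
Set $Z=U/G_1$ and $Z_2=U/G_{12}$. By \ref{local} the map $Z_2\to Z\times_PZ$
is bijective outside the diagonal. The preimage $D_{12}/G_{12}$ of the
diagonal maps bijectively onto the complement of $U_{G_1}/G_1$ in $Z$. Since
$U_{G_1}$ is Stein, $Z_2$ and $Z\times_PZ$ have the same cohomology in degrees
at most $4$, as in \ref{twofactors}. So \ref{casimir} applies to $Z$ and to
the class of $D_{12}$.

\emph{Case $\Hh^1(Z)\neq0$.} Take $t\colon Z\to C$ as in \ref{casimir}, 3),
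and let $t_a\colon U\to C$ be the induced maps. A general fiber of
$Z_2\to C\times C$ is $t^{-1}(c_1)\times_Pt^{-1}(c_2)$, which is connected by
Fulton--Hansen. Hence all fibers are connected. As the class of $D_{12}$ is a
pullback from $C\times C$, its support is a union of fibers. It maps onto the
diagonal, because no fiber of $t$ lies in the Stein space $U_{G_1}/G_1$.
Therefore $\{t_a=t_b\}=\mu D_{ab}$, with the same $\mu$ on all transposition
mirrors. At a point where $W_u=\Sy_3$ permutes $1,2,3$, the identity
$(t_1-t_2)+(t_2-t_3)+(t_3-t_1)=0$, written in a local coordinate of $C$, gives
a linear relation between the three forms $(z_a-z_b)^\mu$. So $\mu=1$, and we
take $\cC=C\times P$.

\emph{Case $\Hh^1(Z)=0$.} Then $\Hh^1(Z_2)=0$ and $\Hh^2(Z)$ is spanned by
divisors. So $D_{12}$ is $\QQ$-linearly equivalent to the sum of the two
pullbacks of a $\QQ$-divisor on $Z$. After an \'etale refinement we can
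therefore assume that, for distinct indices $a,b,i,j$, the divisors
\[
E_1=D_{ab}+D_{ij},\qquad E_2=D_{ai}+D_{bj},\qquad E_3=D_{aj}+D_{bi}
\]
are linearly equivalent. Let $\lambda$ be a rational function with divisor
$E_2-E_3$.

We claim that $\lambda$ is constant on $E_1$. The reflection $s$ in a
component of $E_1$ exchanges $E_2$ and $E_3$. So $\lambda\cdot s^*\lambda$ is
constant, and $\lambda$ is a nonzero constant on that component. Now restrict
to a general complete intersection surface. There $E_1$ is nef and
$E_1^2=E_2E_3>0$, so $E_1$ is connected. The stabilizers along the surface
have rank at most $2$, so by \ref{local} $E_1$ is smooth where it meets
$E_2\cup E_3$. Hence the constants agree, which proves the claim.

We normalize $\lambda=\lambda(a,b;i,j)$ to be $1$ on $E_1$. Then
$\divi(\lambda-1)=E_1-E_3$. By uniqueness $G$ permutes these functions, and
$\lambda(a,b;i,j)\lambda(b,e;i,j)=\lambda(a,e;i,j)$. Set $t_1=\infty$,
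$t_2=0$, $t_3=1$ and $t_a=\lambda(a,3;2,1)$ for $a\geq4$. With
$D_0=D_{12}+D_{13}-D_{23}$ we find
\[
\divi(t_a-t_b)=D_{ab}-D_{1a}-D_{1b}+D_0\qquad(a,b\geq2).
\]
The cross-ratios of the $t_a$ have the same divisors and the same
normalization as the functions $\lambda$, so they are equal to them.

We now spread these $N$ points of $\PP^1(\CC(U))$ over $U$. Near a point
$u\in U$ choose equations $\sigma_a$ of $D_{1a}$ and $\varphi$ of $D_0$. In
$\CC(U)^2$ set
\[
w_1=(\varphi,0),\qquad w_a=\sigma_a\cdot(t_a,1)\quad(a\geq2),\qquad
[w,w']=\det(w,w')/\varphi .
\]
Then $[w_a,w_b]$ is an equation of $D_{ab}$. Let $\mathcal F$ be the
$\cO_u$-module of those $w$ for which $[w,w_1]$, $[w,w_2]$ and $[w,w_3]$ are
regular. It contains all the $w_a$, and it is isomorphic to the module of
relations among $[w_2,w_3]$, $[w_3,w_1]$, $[w_1,w_2]$. By \ref{local} these
three functions generate the unit ideal or a complete intersection ideal of
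codimension $2$. So $\mathcal F$ is free of rank $2$. In codimension $1$ one
of the three functions is a unit, so the pairing is perfect on $\mathcal F$.
The zero locus of $w_a\in\mathcal F$ lies in all the $D_{ab}$, so it has
codimension greater than $2$ and is empty. Thus $\PP(\mathcal F)$ has sections
$x_a$ with $\{x_a=x_b\}=D_{ab}$.

A birational identification between two such local models, linear on the
generic fiber and respecting the sections, is an isomorphism in codimension
$1$, where three of the sections are disjoint. It is then an isomorphism
everywhere, since $\PGL_2$ is affine. So the models glue to a $\PP^1$-bundle
on $U$, and $G$ acts on it because it permutes the cross-ratios. A reflection
fixes three distinct points of a general fiber over its mirror, so it acts
trivially on all fibers over the mirror. Hence all stabilizers act trivially
on the fibers, and the bundle descends to $P$. It has the form $\PP(\cE)$
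because the Brauer group of $P$ is trivial.
\end{proof}

On a flat of type $(10)$, the maps $x_a$ attached to its ten indices coincide.
They define a map $R\to\cC$.

\begin{lem}\label{dichotomy}
If $\bl$ is fibered, then $\cC\simeq C\times P$ and the induced map $R\to C$
is not constant. Otherwise $\cC=\PP(\cE)$, the class $\xi\in\Hh^2(R)$ is the
pullback of $\frac12c_1(T_{\cC/P})$, and the square of the latter class is
$ch^2$.
\end{lem}
\begin{proof}
On a flat of type $(10,10)$ the collision divisor is the restriction of
$D_{ab}$, where $a$ and $b$ are indices of the two factors. So $\delta$ is the
pullback of the diagonal of $\cC\times_P\cC$. In particular, if $\cC$ is a
product, then $R\to C$ is not constant and $\bl$ is fibered.

Let $\cC=\PP(\cE)$ and $\xi'=\frac12c_1(T_{\cC/P})$. The diagonal has class
$\xi'_1+\xi'_2$, so $\xi'$ pulls back to $\xi$. Moreover
$4\xi'^2=c_1(\cE)^2-4c_2(\cE)$, which must then be $4ch^2$.

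It remains to show that $\PP(\cE)$ is trivial if $\bl$ is fibered. In this
case $c=0$, so after a twist $c_1(\cE)=c_2(\cE)=0$. Take a smooth projective
curve mapping nontrivially to a fiber of a fibration of $R$. Over it
$\PP(\cE)$ has a section of self-intersection $0$, so the pullback of $\cE$ is
semistable. By openness the same holds for a general $\PGL_{n+1}$-translate of
the map to $P$. Hence $\cE$ is semistable. A semistable bundle with vanishing
Chern classes is an iterated extension of unitary flat bundles
\cite[Theorems 1 and 2]{Sim92}, so on $P$ it is trivial.
\end{proof}

\section{Monodromy along a spherical space form}

This section contains the proof of Theorem \ref{B}. We may pass to an \'etale
refinement, so we assume that \ref{rho} and \ref{curve} hold for all unbounded
blocks. The given map $M\to P-B$ lifts to a map $\Sph\to U-\pi^{-1}(B)$ which
is equivariant for the monodromy $\Gamma\to G$. We will show that $\Gamma$
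preserves all mirrors other than the diagonal ones.

Recall that $\Gamma$ is perfect and that all its central extensions split. Its
only proper nontrivial normal subgroup is $\{\pm1\}$, so an element of order
$5$ survives in every nontrivial quotient. Moreover $\Hh^2(M,\ZZ)=0$.

\begin{lem}\label{BU}
\begin{enumerate}
\item If $\gamma\in\Gamma$ has order $5$, there is no $\gamma$-equivariant map
from $\Sph$ to a manifold of real dimension at most $200$ on which $\gamma$
acts freely.
\item If $V$ is a complex representation of $\Gamma$, every equivariant map
$\Sph\to\PP(V)$ lifts to an equivariant map $\Sph\to V-0$.
\item If $\Gamma$ acts on a smooth connected projective curve $C$ and there is
an equivariant map $\Sph\to C$, then the action is trivial.
\end{enumerate}
\end{lem}
\begin{proof}
Point 1) is Dold's form of the Borsuk--Ulam theorem \cite{Dol83}, since $\Sph$
is $202$-connected. Point 2) holds because every line bundle on $M$ is
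trivial. For 3), a nontrivial action on $\PP^1$ comes from a free action on
$\CC^2-0$, which is excluded by 1) and 2). If $C$ has positive genus, lift the
map to the universal cover of $C$. This lifts the action to an action by
isometries, which has a fixed point. So $\Gamma$ acts through a cyclic group,
hence trivially.
\end{proof}

\begin{lem}\label{first}
The group $\Gamma$ preserves every mirror of a bounded block. For an unbounded
block we have $\rho(\Gamma)=1$.
\end{lem}
\begin{proof}
In the situation of \ref{bounded}, lift $\Gamma\to\overline W$ to
$\Gamma\to W$. By \ref{BU}, 2) there is an equivariant map
$\Sph\to V^{\mathrm{reg}}$. Since $W$ acts freely on $V^{\mathrm{reg}}$, the
homomorphism $\Gamma\to W$ is trivial by \ref{BU}, 1).

The map $M\to P$ is null-homotopic, because $\Hh^2(M,\ZZ)=0$ and $\dim M<2n$.
So the family of \ref{curve} is topologically trivial over $M$, with fiber $C$
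say. The $x_a$ then give a map from $\Sph$ to the space of $N$ distinct
ordered points of $C$, equivariant via $\rho$. If $\rho(\Gamma)\neq1$, an
element of order $5$ has an orbit of five indices. Projecting to these five
points contradicts \ref{BU}, 1).
\end{proof}

\begin{lem}\label{fibered}
If the unbounded block $\bl$ is fibered, then $\Gamma$ preserves its
transposition mirrors.
\end{lem}
\begin{proof}
By symmetry it is enough to consider the components of $D_{12}$. By
\ref{dichotomy} we have maps $t_a\colon U\to C$, and they are
$\Gamma$-invariant by \ref{first}. Let $\Theta\subset C$ be the image of
$\theta$, which is finite by \ref{theta}. If $a$ is an index of a large factor
$G(m,p,r)$ of $W_u$ and $t_a(u)\notin\Theta$, then $m=1$.

Let $U\to S$ and $U\to C_a$ be the Stein factorizations of $\tau=(t_1,t_2)$
and of $t_a$. We claim that $S$ is \'etale over $(C-\Theta)^2$. Consider a
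fiber of $U\to S$ over this open set. Since $U_{G_1}$ and $U_{G_2}$ are Stein,
it has a subvariety of codimension at most $4$ in $U$ along which both $1$ and
$2$ are moved by the stabilizer. By \ref{deep} it has a point $u$ at which $1$
and $2$ are indices of large factors, necessarily with $m=1$. For $a=1,2$ the
differential of $t_a$ at $u$ is fixed by $W_u\cap G_a$. So it is the sum of a
$W_u$-invariant form and a multiple of $z_a$, and this multiple is nonzero
because $\{t_a=t_b\}=D_{ab}$. Hence $\tau$ is a submersion at $u$. Then
$S\to C\times C$ has a local section through the image of $u$. As $S$ is
normal, the claim follows.

The group $\Gamma$ acts trivially on $C_1$ and $C_2$ by \ref{BU}. Over a
product $C_1'\times C_2'$ of dense open subsets, $S$ is the covering attached
to a subgroup $K\subseteq\pi_1(C'_1)\times\pi_1(C'_2)$. This subgroup surjects
onto both factors, because $S\to C_a$ has connected fibers. By Goursat's lemma
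$K$ is the fiber product over a common quotient, and the automorphism group of
the covering is the center of that quotient. So the perfect group $\Gamma$
acts trivially on $S$.

By \ref{local} the singular locus of $D_{12}$ is a union of flats
$O=\{z_1=z_2=0\}$, along which $m\geq2$. By \ref{deep} each nonempty fiber of
$t_{1|O}$ has a point where $1$ is an index of a large factor. So
$t_1(O)\subseteq\Theta$. Now let $H$ be a component of $D_{12}$. The map $t_1$
is not constant on $H$ by \ref{dichotomy}, so we can choose $y\in H$ with
$t_1(y)\notin\Theta$. The fiber of $U\to S$ through $y$ lies in the smooth
locus of $D_{12}$, so $H$ is the only component which meets it. Since $\Gamma$
preserves this fiber and $D_{12}$, it preserves $H$.
\end{proof}

\begin{lem}\label{nonfibered}
If the unbounded block $\bl$ is not fibered, then $\Gamma$ preserves its
transposition mirrors.
\end{lem}
\begin{proof}
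Set $\xi_a=\frac12x_a^*c_1(T_{\cC/P})$, so that $[D_{ab}]=\xi_a+\xi_b$ and
$\xi_a^2=ch^2$. Let $H$ be a component of $D_{12}$ and $\xi=\xi_{1|H}$. Define
divisors $\theta$ and $\varepsilon$ on $H$ by the equations $z_1^m$ and $z_1$,
at the points where $m\geq2$ in \ref{local}. Then
$(D_{12}-H)_{|H}=\theta-\varepsilon$, so
\begin{equation}\label{normal}
[H]_{|H}=2\xi-\theta+\varepsilon .
\end{equation}

\emph{Step 1: $\deg\xi>0$ on $H$.} Set $e_j=\deg(\xi_1\cdots\xi_j)/\deg h^j$,
computed on $U$. The components of $D_{12}$ are conjugate, so $\deg\xi$ is a
positive multiple of $\deg D_{12}^2$, and thus of $c+e_2$. We have $e_2>0$
because $D_{12}$ meets $D_{34}$. This settles the case $c\geq0$.

If $c<0$, rescale $h$ by a positive real number so that $c=-1$, and suppose
that $e_2\leq1$. The class $\sum_a\xi_a$ is $G$-invariant, so it equals
$\kappa h$ with $\kappa=Ne_1$. Multiplying it by $\xi_1\cdots\xi_j$ gives
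\[
\kappa e_j=(N-j)e_{j+1}-je_{j-1}.
\]
For $j=1,2,3$ we deduce in turn that
\[
\kappa^2\leq N(N-2),\qquad \kappa e_3\leq Ne_2+2,\qquad
(N-3)e_4\leq(N+3)e_2+2 .
\]
The divisors $D_{12},D_{13},D_{14},D_{15}$ intersect properly by \ref{local}.
The product of the first two and the product of all four give
\[
3e_2-1\geq0,\qquad 1-10e_2+5e_4\geq0 .
\]
Since $N\geq80$ and $e_2\geq1/3$, we have $5e_4\leq6e_2$. Hence
$1-4e_2\geq0$, a contradiction.

\emph{Step 2: $\deg\theta\leq2\deg\xi$ on $H$.} A flat of type $(10)$ in $H$
gives a map $R\to\overline H$. It is bijective between the closed subsets
where the factor has size at least $11$. By \ref{deep}, 2) it is therefore
injective on $\Hh^2$. The classes $\xi,\theta$ on $H$ come from $\overline H$
and pull back to the classes with the same names on $R$. So the relation in
\ref{theta}, 3) holds on $H$, and the Hodge index inequality gives the claim
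as it did there.

\emph{Step 3.} By \eqref{normal} we now have $\deg H^2>0$ and
$\deg H^2\geq\deg\varepsilon$. Let $H'$ be another component of $D_{12}$. It
is conjugate to $H$, and $H'_{|H}\leq\varepsilon$. The Hodge index theorem
gives the first inequality in
\[
\deg H^2\leq\deg(H\cdot H')\leq\deg\varepsilon\leq\deg H^2 .
\]
So equality holds throughout. This implies that $H$ and $H'$ have the same
class and that $H'_{|H}=\varepsilon$. Thus any two components of $D_{12}$ meet
transversally along one and the same smooth subvariety of codimension $2$. On
its blow-up their strict transforms are disjoint and have the same class.

If there are at most two components, $\Gamma$ preserves them because it is
perfect. Otherwise we use \cite[Theorem 2.1]{Tot00}: three or more disjoint
connected divisors with proportional classes are, up to multiples, fibers of a
map with connected fibers onto a smooth curve. This map is determined by the
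divisors, so it is $\Gamma$-equivariant. The image of $\Sph$ avoids the center
of the blow-up, so $\Gamma$ acts trivially on the curve by \ref{BU}. It
therefore preserves each component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $G'$ be the normal subgroup generated by the groups $W_H$, where $H$ is a
mirror of a bounded block or a transposition mirror of an unbounded block. By
the last three lemmas $\Gamma$ preserves each such $H$. Since $W_H$ acts on
the normal bundle of $H$ by a faithful character, the image of $\Gamma$
centralizes $W_H$. So it centralizes $G'$.

The cover $U/G'\to P$ is branched at most along the image $B'$ of the diagonal
mirrors. We claim that $B'$ has normal crossings outside a subset of
codimension $3$ in $P$. This is clear at the points where $W_u$ is a product
of factors of rank $1$. An irreducible group of rank $2$ which has a diagonal
mirror is a parabolic subgroup $G(m,p,2)$ of a large factor, by \ref{deep}.
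Its diagonal mirrors are $z_1z_2=0$, and their image is smooth because
$(z_1z_2)^{m/p}$ is a basic invariant. This proves the claim.

A general plane section of $B'$ is thus a nodal curve, and $\pi_1(P-B')$ is
abelian by the theorem of Zariski, Fulton and Deligne \cite[\S8]{FL81}. So
$G/G'$ is abelian and the image of $\Gamma$ lies in $G'$. This image is then
both abelian and perfect, hence trivial.
\end{proof}

\section{A projective variety with one singular point}

We finally prove Theorem \ref{A}. We first show that a branch divisor cannot
pass through our singular point. We then construct a variety which is
dominated by a projective space in a way that allows us to apply Theorem
\ref{B}.

\begin{lem}\label{noreflections}
Let $K\subset\GL(T)$ be a finite group. If the germ of $T/K$ at the origin is
isomorphic to that of $(\CC^2)^{\oplus k}/\Gamma$, then $K$ contains no
reflections.
\end{lem}
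\begin{proof}
Let $W=\prod W_i$ be the subgroup generated by the reflections, so that
$T/W=T^W\times\prod T_i/W_i$ is an affine space. By \cite{Pri67} the action of
$K/W$ on it is isomorphic to that of $\Gamma$ on $(\CC^2)^{\oplus k}$. So it
is free outside the origin. If $\Gamma$ permuted the spaces $T_i/W_i$
nontrivially, an element of order $5$ would permute five of them cyclically
and would have a nonzero fixed point. Hence $\Gamma$ acts on each $T_i/W_i$,
preserving the grading.

A degree of $W_i$ of multiplicity one would give a one-dimensional, hence
trivial, subrepresentation of the cotangent space at the origin. So all
degrees of $W_i$ are repeated. By the Shephard--Todd tables, $W_i$ has rank
$2$ and two equal degrees. Then $\Gamma$ acts linearly on $T_i/W_i=\CC^2$ and
preserves the discriminant, which consists of at most three lines. It
therefore preserves a line, and fixes it pointwise. This is impossible, so
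$W=1$.
\end{proof}

\begin{prop}\label{construction}
There is a rational projective variety $X$ whose only singular point $x$ has
type $(\CC^2)^{\oplus k}/\Gamma$, an open subset $\Omega$ of a projective
space with complement of codimension at least $1000$, and a smooth morphism
$q\colon\Omega\to X-x$ with the following property. For every small conical
neighborhood $X_x$ of $x$, there is a map $M\to\Omega$ whose composite with
$q$ lands in $X_x-x$ and induces an isomorphism $\pi_1(M)\to\pi_1(X_x-x)$.
\end{prop}
\begin{proof}
The reduced $K^0$-group of $M$ is finite. So we can choose an even $r$ such
that the flat bundle on $M$ attached to $\CC^r=(\CC^2)^{\oplus r/2}$ is
topologically trivial. Then $\Gamma\subset\SL_r$, and there is a map
$M\to\GL_r/\Gamma$ along which the covering $\GL_r$ pulls back to $\Sph$.

\emph{Step 1: representations.} Choose a representation $V_0$ of $\GL_r$ and a
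vector $v_0$ with closed orbit and stabilizer $\Gamma$. Let $(E_0,\varrho)$ be
a polynomial representation obtained by twisting $V_0\oplus\CC\oplus\CC$ by a
power of $\det$. Choose a linear surjection $L\colon(\CC^r)^{\oplus s}\to E_0$
with right inverse $L'$. For $a\in\Mat_r$ set
\[
\mu(a)=\varrho(a)\circ L\circ\operatorname{adj}(a),\qquad
\nu(a)=\det(a)^{b-1}\,a\circ L'\circ\varrho(a)^{-1},
\]
where $b$ is so large that $\nu$ is polynomial. Then $\mu(a)\nu(a)=\det(a)^b$.
For integers $d,e$ set
\[
V=(V_0\oplus\mathfrak{gl}_r\oplus\CC\oplus\det)\otimes{\det}^d,\qquad
W=(\CC^r)^{\oplus s}\otimes{\det}^e,\qquad E=E_0\otimes{\det}^{e+1}.
\]
The map $\mu\colon\Mat_r\times W\to E$ is equivariant, where $\GL_r$ acts on
$\Mat_r$ by left multiplication. Fix $d>0$ so that all weights of the center
on $V$ exceed $rb$.

The vector $v=(v_0,0,1,1)\in V$ has stabilizer $\Gamma$. Its orbit is closed
in the affine open set $\{\chi\neq0\}$, where $\chi$ is the product of the
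last two coordinates. The normal space to the orbit at $v$ is isomorphic to
$E_0$ as a representation of $\Gamma$. By reductivity, such an isomorphism is
the differential of an equivariant map $\{\chi\neq0\}\to E_0$ vanishing on the
orbit. Multiplying by a large power of $\chi$, we obtain, for some $e$, an
equivariant polynomial map $\psi\colon V\to E$ which cuts out the orbit
transversally near $v$. We may assume that all weights of the center on $W$
also exceed $rb$.

\emph{Step 2: the variety $X$.} Set $K=1000$ and
\[
Y=\Big\{(z,a,w)\in V\times\Mat_r^K\times W^K\ \Big|\
\psi(z)=\sum_{i=1}^K\mu(a_i)w_i\Big\}.
\]
All central weights are positive, so the GIT quotient of $Y$ by $\GL_r$ with
respect to $\det$ is projective. Let $Y'\subset Y$ be the open set where some
$a_i$ is invertible. The locus where a given $a_i$ is invertible is the
product of $\GL_r$ and an affine space. So $X'=Y'/\GL_r$ is a smooth,
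irreducible and rational open subset of the quotient.

Let $y_0=(v,0,0)$. Its orbit is closed in $\{\chi\neq0\}$, and the projection
$Y\to\Mat_r^K\times W^K$ is smooth along it. Hence $Y$ is smooth there and
$Y-Y'$ has codimension $K$. The normal space to the orbit is
$\Mat_r^K\times W^K$, which is a sum of copies of $\CC^2$ as a representation
of $\Gamma$. By Luna's slice theorem \cite{Lun73}, a saturated neighborhood of
the orbit is $\GL_r\times^\Gamma\mathbb B$, where $\mathbb B$ is a ball in the
normal space. So the image $x$ of $y_0$ is an isolated singularity of the
required type, and it lies in the closure of $X'$. We obtain $X$ from this
closure by resolving all singularities other than $x$, without changing the
smooth locus.

Since $2K>\dim M$, the map from $M$ to the orbit $\GL_r/\Gamma$ can be
perturbed into $Y'\cap(\GL_r\times^\Gamma\mathbb B)$. The resulting map
$M\to(\mathbb B-0)/\Gamma$ pulls the universal cover back to $\Sph$, so it is
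an isomorphism on $\pi_1$.

\emph{Step 3: the map $q$.} Set $\epsilon_i=\det(a_i)^b$. Let
$\overline\mu\colon W^K\to E$ be the sum of the maps $\mu(a_i)$, and let
$\nu_i\colon E\to W^K$ be $\nu(a_i)$ placed in the $i$-th slot, so that
$\overline\mu\nu_i=\epsilon_i$. Consider the affine space $\mathbb A$ with
coordinates $a\in\Mat_r^K$, $z_1,\dots,z_K\in V$ and $u_1,\dots,u_K\in W^K$.
Give $a$ weight $1$, and give $z_i$ and $u_i$ the weights of $V$ and $W$
decreased by $rb$. All these weights are positive. Since $\psi(0)=0$, we can
write $\psi(\sum\epsilon_iz_i)=\sum\epsilon_i\psi_i$, where the $\psi_i$ are
weighted homogeneous polynomial maps in $a$ and the $z_j$. The formulas
\[
z=\sum_i\epsilon_iz_i,\qquad
w=\sum_i\big(\nu_i\psi_i+(\epsilon_i-\nu_i\overline\mu)u_i\big)
\]
define a $\CC^*$-equivariant map $\Phi\colon\mathbb A\to Y$. Where
$\epsilon_i\neq0$, the operator $\epsilon_i-\nu_i\overline\mu$ maps onto
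$\ker\overline\mu$. So over $Y'$ the map $\Phi$ is a composite of two affine
bundles. In particular it is smooth there and has a continuous section.

To make all weights equal to $1$, replace each coordinate of $\mathbb A$ of
weight $j$ by $\sum_{i=1}^Ky_{i1}\cdots y_{ij}$, using new variables for each
coordinate. This gives a flat homogeneous map from a vector space onto
$\mathbb A$. It is smooth outside codimension $K$, and it has a section with
values in its smooth locus. Remove from the vector space the critical locus
and the preimage of $Y-Y'$, which has codimension $K$. Let $\Omega$ be the
projectivization of what remains. We obtain a smooth map $q\colon\Omega\to X'$,
and the map $M\to Y'\to X'$ of Step 2 lifts to $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $X$ be as in \ref{construction} and suppose that $X=U_0/G_0$, with $U_0$
smooth and $G_0$ finite. We may assume that $U_0$ is connected and that the
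action is faithful. By \ref{noreflections} the stabilizer of a point over $x$
contains no reflections. So over a small punctured neighborhood $X_x-x$ the
cover is \'etale, and its connected components are universal covers. Let
$\Omega'\subseteq\Omega$ be the preimage of the open set over which $U_0\to X$
is \'etale. By \ref{construction} there is a map $M\to\Omega'$ whose monodromy
$\Gamma\to G_0$ is injective.

The variety $U_0\times_X\Omega$ is smooth, because $q$ is smooth. A general
linear space $P$ of dimension $500$ is contained in $\Omega$, and its preimage
in $U_0\times_X\Omega$ is smooth by Bertini's theorem. A connected component
of this preimage is a Galois cover of $P$, \'etale over $P\cap\Omega'$. By the
Lefschetz theorem for open varieties \cite[Part II, \S1.2]{GM88}, the pair
$(\Omega',P\cap\Omega')$ is $500$-connected. So the map $M\to\Omega'$ is
homotopic to a map into $P\cap\Omega'$. Its monodromy is nontrivial, which
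contradicts Theorem \ref{B}.
\end{proof}

\begin{thebibliography}{EHKV01}

\bibitem[ALA18]{ALA18}
R. Auffarth and G. Lucchini Arteche, \emph{Smooth quotients of abelian
varieties by finite groups}, arXiv:1801.00028 (2018).

\bibitem[BBD82]{BBD82}
A. Beilinson, J. Bernstein, and P. Deligne, \emph{Faisceaux pervers},
Ast\'erisque \textbf{100} (1982).

\bibitem[Dol83]{Dol83}
A. Dold, \emph{Simple proofs of some Borsuk--Ulam results}, Contemp. Math.
\textbf{19} (1983), 65--69.

\bibitem[EHKV01]{EHKV01}
D. Edidin, B. Hassett, A. Kresch, and A. Vistoli, \emph{Brauer groups and
quotient stacks}, Amer. J. Math. \textbf{123} (2001), 761--777.

\bibitem[FL81]{FL81}
W. Fulton and R. Lazarsfeld, \emph{Connectivity and its applications in
algebraic geometry}, Lecture Notes in Math., vol. 862, Springer, 1981,
pp. 26--92.

\bibitem[Fuj63]{Fuj63}
R. Fujita, \emph{Domaines sans point critique int\'erieur sur l'espace
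projectif complexe}, J. Math. Soc. Japan \textbf{15} (1963), 443--473.

\bibitem[GL80]{GL80}
T. Gaffney and R. Lazarsfeld, \emph{On the ramification of branched coverings
of $\PP^n$}, Invent. Math. \textbf{59} (1980), 53--58.

\bibitem[GM88]{GM88}
M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[GS15]{GS15}
A. Geraschenko and M. Satriano, \emph{Torus quotients as global quotients by
finite groups}, J. London Math. Soc. (2) \textbf{92} (2015), 736--759.

\bibitem[Kre09]{Kre09}
A. Kresch, \emph{On the geometry of Deligne--Mumford stacks}, Proc. Sympos.
Pure Math., vol. 80, Part 1, Amer. Math. Soc., 2009, pp. 259--271.

\bibitem[KV04]{KV04}
A. Kresch and A. Vistoli, \emph{On coverings of Deligne--Mumford stacks and
surjectivity of the Brauer map}, Bull. London Math. Soc. \textbf{36} (2004),
188--192.

\bibitem[LT09]{LT09}
G. I. Lehrer and D. E. Taylor, \emph{Unitary reflection groups}, Cambridge
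University Press, 2009.

\bibitem[Lun73]{Lun73}
D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France \textbf{33} (1973),
81--105.

\bibitem[Nor83]{Nor83}
M. V. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci.
\'Ecole Norm. Sup. (4) \textbf{16} (1983), 305--344.

\bibitem[Pri67]{Pri67}
D. Prill, \emph{Local classification of quotients of complex manifolds by
discontinuous groups}, Duke Math. J. \textbf{34} (1967), 375--386.

\bibitem[Sim92]{Sim92}
C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES
\textbf{75} (1992), 5--95.

\bibitem[Tak64]{Tak64}
A. Takeuchi, \emph{Domaines pseudoconvexes infinis et la m\'etrique
riemannienne dans un espace projectif}, J. Math. Soc. Japan \textbf{16}
(1964), 159--181.

\bibitem[Tot00]{Tot00}
B. Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian
varieties}, Michigan Math. J. \textbf{48} (2000), 611--624.

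\bibitem[Ulu03]{Ulu03}
A. M. Uluda\u{g}, \emph{On branched Galois coverings $(B_1)^n\to\PP^n$},
arXiv:math/0302180 (2003).

\end{thebibliography}

\end{document}
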